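# "3 is a better quasi order" is equivalent to ATR₀

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over RCA₀, the statement that the three-element antichain is a better quasi order is equivalent to ATR₀. This answers a question of Marcone from 2005. The best previous lower bound was ACA₀⁺. The same method shows that the Δ⁰₂ version of the statement, from which Montalbán derived Fraïssé's conjecture, is unprovable in ATR₀ and even from full bar induction. The versions at the finite Borel levels together axiomatize the Π¹₂ consequences of Π¹₁-CA₀, and the Borel version is unprovable in Π¹₁-CA₀.

## 1. Introduction

Let $\Omega$ be the space of strictly increasing sequences $X=(x_0,x_1,\dots)$ of natural numbers, and let $SX=(x_1,x_2,\dots)$. A quasi order $Q$ is a *better quasi order* (bqo) if for every continuous $F:\Omega\to Q$ there is an $X$ with $F(X)\le_Q F(SX)$. Over RCA₀ we use the usual formulation with barriers, as in [FMPS]. Replacing "continuous" by "$\Delta^0_m$" or "Borel" gives the notions of $\Delta^0_m$-bqo and Borel-bqo.

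Write $\bar n$ for the antichain with $n$ elements. Call a colouring $F$ of $\Omega$ *proper* if $F(X)\ne F(SX)$ for all $X$. Then "$\bar3$ is bqo" says that there is no continuous proper 3-colouring.

### Previous results

Marcone [Ma1] showed that RCA₀ proves that $\bar2$ is bqo, and asked for the strength of "$\bar3$ is bqo"; see also [Ma2]. The statement follows from the clopen Ramsey theorem, so it is provable in ATR₀. The best known lower bound is due to Freund [Fr1]: it implies ACA₀⁺, that is, iteration of the Turing jump along $\omega$. Freund, Marcone, Pakhomov and Soldà [FMPS] reduced the corresponding question for every finite partial order to this one.

Montalbán [Mo] proved Fraïssé's conjecture in ATR₀ + "$\bar3$ is $\Delta^0_2$-bqo". A proof of the latter statement in ATR₀ would therefore have determined the strength of Fraïssé's conjecture, which is a long-standing open problem [FKM]. The known bounds for "$\bar3$ is $\Delta^0_2$-bqo" are that it implies ATR₀ [Fr1] and is provable in the theory $\Pi^1_1\text{-CA}_0^\Gamma$ of [Fr2].

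### New results

**Theorem A.** Over RCA₀, "$\bar3$ is bqo" is equivalent to ATR₀.

To state the other results, we recall three principles.

* **BI** is ACA₀ plus transfinite induction for all formulas of second-order arithmetic.
* **TLPP** is Towsner's transfinite leftmost path principle [To]: for every well-order $\alpha$, every ill-founded tree $T\subseteq\mathbb N^{<\mathbb N}$ has a path $p$ such that no path computable from $(T\oplus p)^{(\alpha)}$ is lexicographically smaller than $p$.
* $\mathsf R_k$ says that every set $Z$ lies in a coded $\omega$-model of ACA₀ + "the $k$-th hyperjump of $Z$ exists". This is a form of the principle $\beta^1_0\mathsf{RFN}(k)$ of Suzuki and Yokoyama [SY].

**Theorem B.** Over ACA₀, "$\bar3$ is $\Delta^0_2$-bqo" implies TLPP. Hence it is not provable in ATR₀, nor in BI.

**Theorem C.**

1. For each $k\ge1$, over ACA₀, "$\bar3$ is $\Delta^0_{k+1}$-bqo" implies $\mathsf R_k$. Hence ACA₀ together with all these statements axiomatizes exactly the Π¹₂ consequences of Π¹₁-CA₀.
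2. Over ATR₀, "$\bar3$ is Borel-bqo" implies that every set lies in a coded $\omega$-model of Π¹₁-CA₀. Hence it is not provable in Π¹₁-CA₀.

We do not determine the exact strength of "$\bar3$ is $\Delta^0_2$-bqo", which now lies between TLPP and $\Pi^1_1\text{-CA}_0^\Gamma$. Nor do we decide whether ATR₀ proves Fraïssé's conjecture. Theorem B shows that such a proof cannot go through Montalbán's hypothesis.

### Method and credits

In their study of the open and clopen Ramsey theorems, Marcone and Valenti [MV, §3.1] extract paths from homogeneous sets in two ways.

* A clopen condition forces consecutive entries to code strings $\sigma_0\sqsubset\sigma_1\sqsubset\cdots$, whose union is a path.
* An open set, going back to Solovay [So], forces a solution to dominate a path. The path is then recovered by compactness.

The statement "$\bar3$ is bqo" gives control over the tails $S^nX$ of a single $X$. In Lemma 3 we use a chain of strings, resembling that of the first device, to turn convergence along tails into exact computation and domination. That allows us to iterate the jump along any well-order, and it makes the second device available without homogeneous sets.

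The recolouring in Lemma 1 is standard; compare [KST, Ma1]. Using entries of $X$ as time bounds for jumps goes back to Jockusch [J] and Clote [C]. A connection between domination and colourings of the shift graph also appears in [TV].

## 2. Conventions and cited facts

Unless stated otherwise, we work in ACA₀. Sets are identified with their characteristic functions. Convergence of functions is pointwise, so each coordinate is eventually constant. We write $f\le^*X$ if $f(n)\le x_n$ for all large $n$.

For a well-order $\alpha$, the *jump hierarchy along $\alpha$ over $f$* is the set $H\subseteq\alpha\times\mathbb N$ whose columns satisfy
$$H_a=(f\oplus H_{<a})',\qquad\text{where } H_{<a}=\{\langle b,e\rangle\in H: b<_\alpha a\}.$$
If it exists, we put $f^{(\alpha)}=f\oplus H$.

We use the following known results.

* **(K1)** Over RCA₀, "$\bar3$ is bqo" implies ACA₀ [Fr1]. WKL₀ proves that defining bqo by barriers or by blocks gives the same notion [CMS].
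* **(K2)** ACA₀ proves König's lemma and arithmetical transfinite induction. Over ACA₀, ATR₀ is equivalent to the existence of all jump hierarchies. ATR₀ proves the clopen Ramsey theorem, and Π¹₁-CA₀ proves the $\Sigma^0_m$ Ramsey theorem for each $m$. See [Si, III.7, V.2, VIII.3, V.9, VI.6].
* **(K3)** BI proves ATR₀ [Si, VII.2.19]. Over ACA₀, TLPP implies that every set lies in a coded $\omega$-model of BI. Its arithmetical special case already does so [Fr2, §2].
* **(K4)** Every Π¹₂ theorem of Π¹₁-CA₀ is provable in ACA₀ + $\mathsf R_k$ for some $k$ [SY, §3].
* **(K5)** Let $M\models$ ACA₀, and let $N$ be a Turing ideal of $M$. If each $Y\in N$ has a hyperjump in the sense of $M$, and that hyperjump lies in $N$, then $N\models$ Π¹₁-CA₀ [SY, §2.3].

Fix a standard natural number $k$. A **$k$-map** is a total function $F$ from $\Omega$ to $\mathbb N$ or $\mathbb N^{\mathbb N}$ such that a fixed program computes $F(X)$ from the $k$-th Turing jump of $X\oplus Z$, for a fixed parameter $Z$. A *family* of $k$-maps is given by one parameter and one program, which takes the index as an additional input.

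If $F$ is a $k$-map, then $(F\circ S^n)_n$ is a family of $k$-maps. Any total function computed uniformly from $X$ and the values of a family of $k$-maps is again a $k$-map. The relation $F(S^nX)(i)=j$ is arithmetical in $X$ and $Z$.

Let $\mathsf B_k$ be the statement:

> No $k$-map $\Omega\to\{0,1,2\}$ is a proper colouring.

By Post's theorem, $\mathsf B_k$ expresses that $\bar3$ is $\Delta^0_{k+1}$-bqo. For $k=1$, the limit lemma shows that this agrees with the definition by eventually constant approximations in [Mo] and [Fr2, §3].

Over RCA₀, "$\bar3$ is bqo" implies ACA₀ + $\mathsf B_0$. Indeed, ACA₀ holds by (K1). Given a $0$-map $F:\Omega\to\{0,1,2\}$, consider the nonempty increasing strings $s$ on which the program halts within $|s|$ steps without reading beyond $s$. The $\sqsubseteq$-minimal such strings form a block, and $F$ is induced by a function on this block. By (K1), $F$ is not proper.

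## 3. Convergence along an orbit

The *orbit* of $X$ is the sequence $X,SX,S^2X,\dots$.

**Lemma 1.** Assume $\mathsf B_k$. Every $k$-map $c$ into a six-element set is constant on some orbit.

*Proof.* Suppose not. Then
$$r(X)=\min\{n\ge1:c(S^nX)\ne c(X)\}$$
is total, so it is a $k$-map. If $c(X)=c(SX)$, then $r(SX)=r(X)-1$. Hence $X\mapsto(c(X),\,r(X)\bmod 2)$ is a proper colouring with 12 colours.

Now let $F$ be a $k$-map that is a proper colouring with values in $\{0,\dots,m\}$, where $m\ge3$. Define
$$G(X)=\begin{cases}F(SX)&\text{if }F(SX)<m,\\ \min\big(\{0,1,2\}\setminus\{F(X),F(S^2X)\}\big)&\text{if }F(SX)=m.\end{cases}$$
This is a $k$-map with values below $m$. To see that it is proper, note that $F(SX)\ne F(S^2X)$ and consider three cases.

* If both values are below $m$, they are $G(X)$ and $G(SX)$.
* If $F(SX)=m$, then $G(SX)=F(S^2X)\ne G(X)$.
* If $F(S^2X)=m$, then $G(X)=F(SX)\ne G(SX)$.

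Nine such reductions give a proper 3-colouring, contradicting $\mathsf B_k$. ∎

A **$k$-test** is a family $(t_i)_{i\in\mathbb N}$ of $\{0,1\}$-valued $k$-maps. We say that $X$ **passes** the test if, for every $i$, the sequence $(t_i(S^nX))_n$ is eventually constant. Finitely many tests can be merged into one.

**Lemma 2.** Assume $\mathsf B_k$. Every $k$-test is passed by some $X$.

*Proof.* Let $d(X)$ be the least $i<x_0$ with $t_i(X)\ne t_i(SX)$, and let $d(X)=x_0$ if there is none. Put
$$c(X)=\Big(\operatorname{sgn}\big(d(SX)-d(X)\big),\ t_{d(X)}(X)\Big).$$
By Lemma 1, $c$ is constant on the orbit of some $X$. Write $d_n=d(S^nX)$.

The constant sign is not $-1$, since the $d_n$ are natural numbers.

Suppose it is $0$, so that all $d_n$ equal some $D$. Choose $n$ with $x_n>D$. By the definition of $d$, we have $t_D(S^nX)\ne t_D(S^{n+1}X)$. These are the second coordinates of $c(S^nX)$ and $c(S^{n+1}X)$, a contradiction.

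So the sign is $+1$, and $d_n\ge n$ for all $n$. Hence $t_i(S^nX)=t_i(S^{n+1}X)$ whenever $n>i$. ∎

For a $k$-map $F:\Omega\to\mathbb N^{\mathbb N}$, define its **diagonal** by
$$\widehat F(X)(i)=F(S^iX)(i).$$
Let $\sigma_F(X)$ be the longest common initial segment of $F(X)$ and $F(SX)$ whose length and entries are all at most $x_0$. Put
$$u_F(X)=\begin{cases}1&\text{if }\lfloor|\sigma_F(SX)|/2\rfloor>\lfloor|\sigma_F(X)|/2\rfloor,\\0&\text{otherwise.}\end{cases}$$
Both $\widehat F$ and $u_F$ are $k$-maps. They are obtained uniformly from $F$, so families yield families.

**Lemma 3.** Suppose that $F(S^nX)\to f$ and that $(u_F(S^nX))_n$ is eventually constant. Then:

1. $\widehat F(S^nX)=f$ for all large $n$;
2. $f\le^*X$.

*Proof.* Write $\sigma_n=\sigma_F(S^nX)$. By convergence, each initial segment of $f$ is an initial segment of $\sigma_n$ for all large $n$. In particular $|\sigma_n|\to\infty$. So $u_F(S^nX)=1$ for infinitely many $n$, and therefore for all $n$ from some $N$ on.

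For $n\ge N$ it follows that $|\sigma_{n+1}|>|\sigma_n|$ and $|\sigma_n|\ge2(n-N)$. Both $\sigma_n$ and $\sigma_{n+1}$ are initial segments of $F(S^{n+1}X)$. Hence
$$\sigma_N\sqsubset\sigma_{N+1}\sqsubset\cdots,$$
and the union of this chain is $f$.

If $m>2N$, then $|\sigma_m|>m$. So for all $i\le m$,
$$F(S^mX)(i)=\sigma_m(i)=f(i)\le x_m.$$
Taking $m=n+i$ with $n>2N$ gives (1). Taking $i=m$ gives (2). ∎

**Lemma 4.** For every $k$-map $F:\Omega\to\mathbb N^{\mathbb N}$ there is a $k$-test with the following property. If $X$ passes it and $F(S^nX)\to f$, then $g\le^*X$ for every function $g\le_T f$.

*Proof.* Let $D_e(X)(i)=\Phi_e^{F(X)}(i)$ if this computation halts within $x_0$ steps, and let $D_e(X)(i)=0$ otherwise. Take the test $(u_{D_e})_e$. If $F(S^nX)\to f$ and $g=\Phi_e^f$ is total, then $D_e(S^nX)\to g$, because each halting computation uses finitely much of its oracle. Now apply Lemma 3(2) to $D_e$. ∎

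## 4. Jump hierarchies and Theorem A

**Proposition 5.** Let $\alpha$ be a well-order and let $A:\Omega\to\mathbb N^{\mathbb N}$ be a $k$-map. There is a $k$-test with the following property. If $X$ passes it and $A(S^nX)\to f$, then $f^{(\alpha)}$ exists, and $g\le^*X$ for every function $g\le_T f^{(\alpha)}$.

*Proof.* Adjoin a largest element $\top$ to $\alpha$. For $a\in\alpha\cup\{\top\}$, define
$$G_a(X)=A(X)\oplus E_a(X),$$
$$E_a(X)=\big\{\langle b,e\rangle:\ b<_\alpha a\text{ and }\Phi_e^{\widehat{G_b}(X)}(e)\text{ halts within }x_0\text{ steps}\big\}.\tag{$*$}$$

*The $G_a$ form a family of $k$-maps.* Let $Z$ code $\alpha$ and the parameter of $A$. The $k$-th jump of $S^iX\oplus Z$ is computable from that of $X\oplus Z$, uniformly in $i$. So the recursion theorem gives a single program that evaluates $G_a(X)(j)$ by following these equations. One evaluation makes finitely many recursive calls, each for a value $G_b(S^iX)(i)$ with $b<_\alpha a$.

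To prove totality, fix $X$ and consider the statement
$$\theta(a):\quad G_a(S^nX)(j)\text{ is defined for all }n,j.$$
It is arithmetical in $X$ and $Z$. If $\theta(b)$ holds for all $b<_\alpha a$, then $\theta(a)$ holds. By arithmetical transfinite induction, $\theta(a)$ holds for all $a$.

*The test.* It consists of:

* the maps $X\mapsto E_a(X)(j)$, for all $a$ and $j$;
* the maps $u_{G_a}$, for all $a$;
* the test that Lemma 4 gives for $G_\top$.

*Verification.* Suppose that $X$ passes the test and $A(S^nX)\to f$. By the first part of the test, $G_a(S^nX)$ converges for each $a$. Call the limit $g_a$. The whole sequence $(g_a)_a$ exists by arithmetical comprehension.

By the second part of the test and Lemma 3(1), for each $b$ we have $\widehat{G_b}(S^nX)=g_b$ for all large $n$. Substitute $S^nX$ for $X$ in $(*)$ and let $n\to\infty$. The time bound $x_n$ tends to infinity, so
$$g_a=f\oplus\{\langle b,e\rangle:b<_\alpha a,\ e\in g_b'\}.$$
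Put $H=\{\langle b,e\rangle:b\in\alpha,\ e\in g_b'\}$. Then $g_a=f\oplus H_{<a}$, and so $H_a=g_a'=(f\oplus H_{<a})'$ for every $a\in\alpha$. Thus $H$ is the jump hierarchy and $g_\top=f^{(\alpha)}$.

The domination claim follows from the third part of the test. ∎

**Proof of Theorem A.** ATR₀ proves that $\bar3$ is bqo, by the clopen Ramsey theorem.

Conversely, assume that $\bar3$ is bqo. By Section 2, ACA₀ and $\mathsf B_0$ hold. Let $f$ and a well-order $\alpha$ be given. Apply Proposition 5 with $k=0$ to the constant map $A(X)=f$. By Lemma 2, some $X$ passes the resulting test, so $f^{(\alpha)}$ exists. By (K2), ATR₀ holds. ∎

Theorem A also determines the strength of several basic facts of bqo theory.

**Corollary 6.** Over RCA₀, each of the following is equivalent to ATR₀.

1. $P$ is bqo, where $P$ is any fixed finite partial order that is not a linear sum of antichains of size at most two.
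2. The disjoint union of two bqos is bqo.
3. The product of two bqos is bqo.
4. If $Q$ is bqo, then so is $Q^{<\omega}$ under Higman's embedding order.

For all other finite partial orders $P$, RCA₀ proves that $P$ is bqo [FMPS, Theorem 3.4]. So (1) completes the classification of finite orders.

*Proof.* For $P$ as in (1), RCA₀ proves that if $P$ is bqo then so is $\bar3$ [FMPS, Corollaries 2.6 and 3.2]. Next, RCA₀ proves that $\bar2$ is bqo. The disjoint union and the product of two copies of $\bar2$ are both $\bar4$, and the words $00,01,11$ form an antichain in $\bar2^{<\omega}$. So each of (1)–(4) implies that $\bar3$ is bqo, and Theorem A applies.

Conversely, (1)–(3) are standard consequences of the clopen Ramsey theorem. Make homogeneous, respectively, the value $F(X)$, the summand containing $F(X)$, or the truth value of $F(X)\le F(SX)$ in the first coordinate. Pakhomov and Soldà [PS] proved (4) in ATR₀. ∎

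## 5. Leftmost paths and Theorem B

For a tree $T\subseteq\mathbb N^{<\mathbb N}$, let
$$T_X=\{\sigma\in T:\sigma(i)\le x_i\text{ for all }i<|\sigma|\}.$$
The set of $X$ for which $T_X$ is finite is the Solovay open set of $T$ used in [MV].

Let $L(T,X)$ be the leftmost path of $T_X$ if $T_X$ is infinite, and the zero function otherwise. By König's lemma, a node of $T_X$ lies on a path exactly when it has extensions of every greater length in $T_X$. This condition is $\Pi^0_1$ in $T\oplus X$. So $(T\oplus X)'$ uniformly decides whether $T_X$ is infinite, and uniformly computes $L(T,X)$.

**Lemma 7.** For all $T$ and $X$, the sequence $L(T,S^nX)$ converges to a function $p$. Moreover:

1. If some $T_{S^nX}$ is infinite, then $p$ is a path of $T$.
2. If $q$ is a path of $T$ and $q\le^*X$, then some $T_{S^nX}$ is infinite and $p\le_{\rm lex}q$.

*Proof.* Write $p_n=L(T,S^nX)$. The trees $T_{S^nX}$ increase with $n$. If all of them are finite, then every $p_n$ is zero.

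Otherwise, from some $N$ on, the $p_n$ form a lexicographically non-increasing sequence of paths of $T$. Once $p_n{\restriction}j$ has stabilized, $p_n(j)$ is non-increasing, so it stabilizes too. By arithmetical induction on $j$, the sequence converges. Its limit $p$ is a path of $T$, and $p\le_{\rm lex}p_n$ for all $n\ge N$.

Finally, let $q\le^*X$ be a path of $T$. For every sufficiently large $n$ we have $q(i)\le x_{n+i}$ for all $i$. Then $q$ is a path of $T_{S^nX}$, and $p\le_{\rm lex}p_n\le_{\rm lex}q$. ∎

**Proof of Theorem B.** Assume $\mathsf B_1$. Let $\alpha$ be a well-order, and let $T$ be a tree with a path $q_0$. The map
$$A(X)=T\oplus L(T,X)$$
is a $1$-map. By Lemma 2, choose an $X$ that passes both the test of Proposition 5 for $A$ and $\alpha$, and the test of Lemma 4 for the constant map with value $q_0$.

Then $q_0\le^*X$. By Lemma 7, $A(S^nX)\to T\oplus p$ for a path $p$ of $T$. By Proposition 5, $(T\oplus p)^{(\alpha)}$ exists, and every path $q$ computable from it satisfies $q\le^*X$. By Lemma 7(2), $p\le_{\rm lex}q$ for each such $q$. This proves TLPP.

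By (K3), ACA₀ + $\mathsf B_1$ therefore proves that BI is consistent. By Gödel's second incompleteness theorem, BI does not prove $\mathsf B_1$. Neither does its subtheory ATR₀. ∎

## 6. Hyperjumps and Theorem C

By the Kleene normal form, fix trees $T_e^Y$, uniformly computable from $e$ and the set $Y$, such that
$$\mathrm{HJ}(Y)=\{e:T_e^Y\text{ has a path}\}.$$

**Proof of Theorem C(1).** Assume $\mathsf B_k$ and fix a set $Z$. Put $F_0(X)=Z$, and for $j<k$ define
$$J_j(X)=\big\{e:(T_e^{F_j(X)})_X\text{ is infinite}\big\},\qquad P_j(X)=\bigoplus_e L\big(T_e^{F_j(X)},X\big),\qquad F_{j+1}=\widehat{J_j}.$$
Both $J_j(X)$ and $P_j(X)$ are uniformly computable from $(F_j(X)\oplus X)'$. So, inductively, $F_j$ is a $j$-map, and $J_j$ and $P_j$ are $(j+1)$-maps.

Let $A(X)$ be the join of all the $F_j(X)$ and $P_j(X)$. This is a $k$-map. By Lemma 2, choose an $X$ that passes the test consisting of the maps $u_{J_j}$ and the test of Proposition 5 for $A$ and $\alpha=\omega$.

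We claim that for each $j\le k$ there is a set $Z_j$ with $F_j(S^nX)=Z_j$ for all large $n$. This holds for $Z_0=Z$. Suppose it holds for some $j<k$. Then the sets $J_j(S^nX)$ eventually increase with $n$, and they converge to
$$Z_{j+1}=\big\{e:(T_e^{Z_j})_{S^nX}\text{ is infinite for some }n\big\}.$$
Lemma 3(1) gives $F_{j+1}(S^nX)=Z_{j+1}$ for all large $n$. This proves the claim.

By the claim and Lemma 7, $P_j(S^nX)$ converges to a function $\bigoplus_e p_{j,e}$, and:

* **(a)** if $e\in Z_{j+1}$, then $p_{j,e}$ is a path of $T_e^{Z_j}$;
* **(b)** if $T_e^{Z_j}$ has a path $q\le^*X$, then $e\in Z_{j+1}$.

Thus $A(S^nX)$ converges to a function $f$ that computes all the $Z_j$ and $p_{j,e}$. By Proposition 5, $f^{(\omega)}=f\oplus H$ exists.

Let $M$ consist of the sets computable from $f\oplus H_{<m}$ for some $m\in\mathbb N$. This is a coded $\omega$-model of ACA₀, since it is a Turing ideal closed under the jump and has a code arithmetical in $f^{(\omega)}$. It contains all the $Z_j$ and $p_{j,e}$. By Proposition 5, every function $q\in M$ satisfies $q\le^*X$. So (a) and (b) give
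$$e\in Z_{j+1}\iff T_e^{Z_j}\text{ has a path in }M.$$
That is, $M\models Z_{j+1}=\mathrm{HJ}(Z_j)$ for all $j<k$. This proves $\mathsf R_k$.

By (K4), the theory ACA₀ + $\{\mathsf B_k:k\ge1\}$ proves every Π¹₂ theorem of Π¹₁-CA₀.

Conversely, ACA₀ is Π¹₂-axiomatizable, and each $\mathsf B_k$ is Π¹₂. It says that for every program and parameter there is an $X$ such that either $F(X)$ is not defined with a value below $3$, or $F(X)=F(SX)$. Moreover, Π¹₁-CA₀ proves $\mathsf B_k$: by (K2), a $k$-map into $\{0,1,2\}$ is constant on all infinite subsequences of some $X$. ∎

**Proof of Theorem C(2).** Work in ATR₀. Define $\omega$-maps, $\omega$-tests and $\mathsf B_\omega$ as before, using the oracle $(X\oplus Z)^{(\omega)}$. Each fibre of an $\omega$-map into $\{0,1,2\}$ is a countable union of uniformly given sets of finite Borel rank, so it has a Borel code. Hence "$\bar3$ is Borel-bqo" implies $\mathsf B_\omega$.

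Lemmas 1–4 and Proposition 5 hold for $k=\omega$ with the same proofs. Indeed, $(S^nX\oplus Z)^{(\omega)}$ is uniformly computable from $(X\oplus Z)^{(\omega)}$. Also, each induction and comprehension in those proofs concerns the orbit of one fixed $X$, so it is arithmetical in the set $(X\oplus Z)^{(\omega)}$.

Now carry out the construction of part (1) for all $j\in\mathbb N$. Programs for $F_j$, $J_j$ and $P_j$ are obtained primitive recursively from $j$. For fixed $X$, their totality on the orbit of $X$ follows by induction on $j$, and this induction is arithmetical in $(X\oplus Z)^{(\omega)}$. So they form families of $\omega$-maps, and their join $A$ is an $\omega$-map.

Choose $X$ as in part (1). The claim that $F_j(S^nX)$ is eventually independent of $n$ is again arithmetical in $(X\oplus Z)^{(\omega)}$, so its inductive proof goes through for all $j$. We obtain a coded $\omega$-model $M$ of ACA₀ and a sequence $(Z_j)_{j\in\mathbb N}\in M$ such that
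$$Z_0=Z,\qquad M\models Z_{j+1}=\mathrm{HJ}(Z_j)\ \text{ for all }j.$$

Let $N$ be the coded $\omega$-model of all sets computable from some $Z_j$. If $Y\le_T Z_j$, then the hyperjump of $Y$ in the sense of $M$ is many-one reducible to $Z_{j+1}$, so it lies in $N$. By (K5), $N\models$ Π¹₁-CA₀, and $Z\in N$.

In particular, ATR₀ + "$\bar3$ is Borel-bqo" proves the consistency of Π¹₁-CA₀. The unprovability claim follows from Gödel's second incompleteness theorem. ∎
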